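\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}
\DeclareMathOperator{\SLE}{SLE}
\DeclareMathOperator{\CLE}{CLE}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\LB}{\mathcal{B}}
\newcommand{\LF}{\mathcal{F}}
\newcommand{\LI}{\mathcal{I}}
\newcommand{\LM}{\mathcal{M}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\epsilon}

\title{The Conformally Invariant Metrics on CLE:\\ Exact Dimension of the Voronoi Interface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
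\maketitle

\begin{abstract}
For $\kappa'\in(4,8)$, the graph distance between the loops of $\CLE_{\kappa'}$ is a conformally invariant metric. We let two complementary boundary arcs compete for the loops in this metric, and we compute the almost sure Hausdorff dimension of the interface between their cells. It equals $((\nu+1)^2-\delta^2)/(2\nu)$, where $\nu=\kappa'/4$ and $\delta$ is the unique parameter at which an explicit integral operator on the line has norm one. The case $\kappa'=6$ gives a new exponent for the scaling limit of critical percolation. We then let $\kappa'\downarrow4$, the regime in which the graph distance becomes the metric on $\CLE_4$ attached to the level lines of the Gaussian Free Field. We prove that the dimension converges and identify the limit through the ground state of an explicit Hamiltonian.

\smallskip\noindent\textbf{Keywords:} Conformal Loop Ensemble, Schramm Loewner Evolution, Gaussian Free Field, conformal welding, Voronoi interface.
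\end{abstract}

\section{Introduction}
The Conformal Loop Ensemble $\CLE_{\kappa'}$ is a random collection of loops which describes the cluster boundaries of critical planar models \cite{She09}. For instance, $\CLE_6$ is the scaling limit of critical site percolation on the triangular lattice \cite{CN06}. When $\kappa'\in(4,8)$ the loops touch each other and the boundary. Counting the loops in a shortest chain of touching loops then defines a metric, and this metric is conformally invariant.

At $\kappa'=4$ the loops are disjoint, but the metric survives. Werner and Wu \cite{WeW13} found a conformally invariant way to grow $\CLE_4$ from the boundary. Wang and Wu \cite{WaW17} realized this growth by level lines of the Gaussian Free Field (GFF), as a step towards a metric on the loops. Kammerer, Kavvadias, Miller and Tian \cite{KKMT} have recently obtained that metric from the rescaled graph distances as $\kappa'\downarrow4$, and proved that it is unique.

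One would now like to know the geometry of these metrics. A single ball grown from the boundary is a Markovian exploration, and much can be computed about it. The next object is the Voronoi interface, along which two growing balls meet. It involves the distances to two different sets and is not completed after any finite number of steps. In this paper we compute its dimension for every $\kappa'\in(4,8)$, together with the limit of this dimension at $\kappa'=4$.

\subsection{The interface between two boundary arcs}\label{ss:main}
Fix $\kappa'\in(4,8)$. Let $\Gamma$ be a non-nested $\CLE_{\kappa'}$ in the unit disc $\U$, and split $\partial\U$ into a left arc and a right arc. The two arcs grow their Voronoi cells in turns, the left one first. At each turn, one side takes the free loops that touch its territory, together with the regions they enclose.

Here is the precise definition. A \textbf{bead} is a Jordan domain with two marked boundary points; one of its two boundary arcs is called \emph{active} and the other \emph{passive}. Generation $\LB_0$ consists of $\U$, with the left arc active. Given a bead $U\in\LB_n$, take the union of its active arc and of the loops of $\Gamma$ in $U$ that touch this arc. The frontier of this set which faces the passive arc is a simple curve $\eta_U$ joining the marked points.
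\begin{itemize}
\item The points of $\overline U$ outside the closed region between $\eta_U$ and the passive arc are \emph{claimed}.
\item The components of $U\setminus\eta_U$ on the passive side are the \emph{children} of $U$. In a child, the arc that lies on $\eta_U$ is passive and the other arc is active.
\end{itemize}
The children of the beads in $\LB_n$ form $\LB_{n+1}$. The \textbf{Voronoi interface} $\LI$ is the set of points of $\U$ that are never claimed.

To state the result, set
\[\nu=\frac{\kappa'}4\in(1,2),\qquad \tau=\frac{\nu-1}2,\qquad S(k)=\frac{\sinh(k/2)}{\sinh(\nu k/2)},\qquad F(x)=\frac{\sin(\pi x/\nu)}{\sin(\pi x)}.\]
Let $J$ be the positive even function on $\R$ (see Equation \eqref{eq:J}) such that
\begin{equation}\label{eq:Jhat}
\int_\R e^{xk}J(k)\,dk=\widehat J(x):=\frac{F(\tau+x)F(\tau-x)}{F(0)F(2\tau)},\qquad |\mathrm{Re}\,x|<1-\tau.
\end{equation}
For $\delta\in(0,2)$, let $T_\delta$ be the operator on $L^2(\R)$ with kernel
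\[T_\delta(k,k')=S(k)\,e^{-\delta(k+k')/2}J(k+k')\,S(k'),\]
and let $\Lambda(\delta)$ be its operator norm.

\begin{theorem}\label{thm:main}
Fix $\kappa'\in(4,8)$. The equation $\Lambda(\delta)=1$ has a unique solution $\delta_*=\delta_*(\kappa')$ in $(1,2)$. Almost surely, the Hausdorff dimension of $\LI$ is
\[d(\kappa')=\frac{(\nu+1)^2-\delta_*^2}{2\nu}.\]
\end{theorem}

When $\kappa'=6$, Equation \eqref{eq:Jhat} reduces to $\widehat J(x)=\sqrt3/(2\cos(2\pi x/3))$, and the kernel is elementary.

\begin{corollary}
The Voronoi interface of $\CLE_6$ almost surely has dimension $(25-4\delta_*^2)/12$, where $\delta_*\in(1,2)$ is the value of $\delta$ for which the operator with kernel
\[\frac{3\sqrt3}{8\pi}\;\frac{\sinh(k/2)}{\sinh(3k/4)}\;\frac{e^{-\delta(k+k')/2}}{\cosh(3(k+k')/4)}\;\frac{\sinh(k'/2)}{\sinh(3k'/4)}\]
has norm one.
\end{corollary}

\subsection{The limit at $\CLE_4$}
Write $\widehat f(v)=(2\pi)^{-1/2}\int f(k)e^{ivk}dk$. For $\delta\in(0,2)$, define
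\[V_\delta(v)=2\,\mathrm{Re}\big[\pi x\cot(\pi x)\big]-2,\qquad\text{where }x=\delta/2+iv,\]
and let $e(\delta)$ be the infimum, over unit vectors $f\in L^2(\R)$, of
\[\mathcal E_\delta(f)=\int k\coth(k/2)\,|f(k)|^2dk+\int V_\delta(v)\,|\widehat f(v)|^2dv.\]

\begin{theorem}\label{thm:limit}
The function $e$ has a unique zero $\delta_4$ in $(1,2)$. Moreover,
\[\lim_{\kappa'\downarrow4}d(\kappa')=2-\frac{\delta_4^2}2,\qquad\qquad\lim_{\kappa'\uparrow8}d(\kappa')=\frac54.\]
\end{theorem}

The value $5/4$ is the dimension of a branch of the uniform spanning tree. A rough numerical evaluation, which plays no role in the proofs, gives $d(6)\approx1.21$ and $2-\delta_4^2/2\approx1.17$.

\begin{remark}
In the coupling of \cite{WaW17}, the two arcs of a $\CLE_4$ advance by level lines of decreasing heights, so their interface is a watershed line of the GFF. We expect its dimension to be $2-\delta_4^2/2$. We do not prove this: Theorem \ref{thm:limit} is a statement about the limit of the dimensions, and several estimates of Section \ref{sec:dim} degenerate at $\kappa'=4$.
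\end{remark}

\subsection{Relation to previous works and outline}
We know of no earlier computation or prediction of $d(\kappa')$ for any $\kappa'$. The following works are the closest in method.
\begin{itemize}
\item Exact SLE formulas were derived from the conformal welding of Liouville quantum gravity (LQG) surfaces by Ang, Holden and Sun \cite{AHS24}. Nolin, Qian, Sun and Zhuang \cite{NQSZ} obtained the percolation backbone exponent in this way. Our main input is the welding theorem of \cite{AHS23}.
\item The description of an exploration by a branching process of boundary lengths, whose Malthusian exponent is a quantum dimension, comes from \cite{BBCK18,MSW21}.
\item The lower bound on the dimension uses the method of Kahane and Peyri\`ere \cite{KP76}; see also \cite{MW86}.
\end{itemize}
Section \ref{sec:lengths} studies the quantum boundary lengths of the beads.
\begin{itemize}
\item Sections \ref{ss:cle} and \ref{ss:weld} recall the facts about CLE and quantum discs that we use.
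\item Section \ref{ss:op} proves the first assertion of Theorem \ref{thm:main}.
\item Section \ref{ss:growth} shows that $\Lambda$ is the mean growth rate of the boundary lengths.
\end{itemize}
Section \ref{sec:dim} turns this growth rate into a dimension.
\begin{itemize}
\item Section \ref{ss:metric} contains the estimates on the LQG metric.
\item Sections \ref{ss:upper} and \ref{ss:lower} complete the proof of Theorem \ref{thm:main}.
\item Section \ref{ss:limit} proves Theorem \ref{thm:limit}.
\end{itemize}
The new step is Section \ref{ss:growth}. Each bead carries two lengths, so the branching process has a continuum of types and its Malthusian exponent does not solve a scalar equation. We show that a Laplace transform in both lengths conjugates its mean operator to the self-adjoint operator $T_\delta$. The length law of the claimed region is not needed as an input, because the welding identity determines it.

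\section{Boundary lengths of the beads}\label{sec:lengths}
Throughout, $\kappa=16/\kappa'\in(2,4)$, $\gamma=\sqrt\kappa$ and $Q=2/\gamma+\gamma/2$. Note that $\nu=4/\gamma^2$.

\subsection{CLE and $\SLE_\kappa(\underline\rho)$}\label{ss:cle}
\begin{proposition}\label{prop:cle}
Given the first $n$ generations, the curves $(\eta_U,U\in\LB_n)$ are independent, and $\eta_U$ is an $\SLE_\kappa(2-\kappa;\kappa-4)$ process in $U$ between the marked points. The force points are next to the starting point, and the weight $2-\kappa$ is on the active side. The curve $\eta_U$ is simple. In a uniformization of $U$, it meets the passive arc in a set of Hausdorff dimension $2-\kappa/2$.
\end{proposition}
\begin{proof}
The loops touching a boundary arc are explored by an $\SLE_{\kappa'}(\kappa'-6)$ process with its force point on the side of that arc. Given these loops, the remaining ones form independent copies of $\CLE_{\kappa'}$ in the components that they do not surround. This is \cite[Theorem 5.4]{She09}, whose hypotheses are proved in \cite{MS16}. By SLE duality and reversibility \cite{MS16}, the opposite boundary of the exploration path is an $\SLE_\kappa(2-\kappa;\kappa-4)$ process. Finally, by \cite{MW17}, the intersection with a side of weight $\rho$ has dimension $1-(\rho+2)(\rho+4-\kappa/2)/\kappa$.
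\end{proof}

\subsection{Quantum discs and conformal welding}\label{ss:weld}
We refer to \cite{DMS21,AHS23} for quantum surfaces. Let $\LM$ be the infinite measure on two-pointed quantum discs of weight $2$. On the strip $\R\times(0,\pi)$, with marked points $\pm\infty$, the field is $h+\mathbf c$, where
\begin{equation}\label{eq:disc}
h=h^\dagger+Y_{\mathrm{Re}\,z}.
\end{equation}
Here $h^\dagger$ is a free-boundary GFF minus its averages on vertical segments. The processes $(Y_t)_{t\ge0}$ and $(Y_{-t})_{t\ge0}$ are copies of $B_{2t}-(Q-\gamma)t$ conditioned to stay negative. The constant $\mathbf c$ is sampled from a multiple of $e^{(\gamma-Q)c}dc$. All these ingredients are independent.

We write $L$ and $R$ for the quantum lengths of the active and passive arcs. We call $\ell=L+R$ the \textbf{length} and $u=L/\ell$ the \textbf{type}. We can normalize $\LM$ so that $(L,R)$ has density
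\[m(L,R)=\frac{(L+R)^{-\nu-1}}{\Gamma(-\nu)}.\]
Given $\ell$, the surface without its marked points is independent of the type \cite{DMS21,AHS23}. A \emph{unit disc} is a sample conditioned on $\ell=1$; its type is uniform on $(0,1)$ unless we specify it. Other lengths are obtained by adding a constant to the field.

A \textbf{chain} is obtained by sampling $T$ from Lebesgue measure on $\R_+$, and concatenating the points of a Poisson point process with intensity $1_{[0,T]}dt\otimes\LM$. Up to a constant factor, this is the thin quantum disc of weight $\gamma^2-2$. Let $q(x,R)$ be the density of its two total lengths. Since
\[\Phi(a,b):=\iint(1-e^{-aL-bR})\,m(L,R)\,dL\,dR=\frac{a^\nu-b^\nu}{a-b},\]
the Laplace transform of $q$ is $1/\Phi$. In particular, $q$ is homogeneous of degree $\nu-3$.

\begin{proposition}\label{prop:weld}
Sample a disc from $\LM$ with lengths $(L,R)$, and cut it along an independent $\SLE_\kappa(2-\kappa;\kappa-4)$ process. The two sides are distributed as a quantum disc of weight $4-\gamma^2$ with lengths $(L,x)$ and an independent chain with lengths $(x,R)$, integrated over $x$, up to a constant factor.
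\end{proposition}
\begin{proof}
This is \cite[Theorem 2.2]{AHS23} with the weights $4-\gamma^2$ and $\gamma^2-2$.
\end{proof}

Let $K(L,x)$ be the length density of the first surface, with the constant factor included. Taking total masses in Proposition \ref{prop:weld} gives
\begin{equation}\label{eq:weld}
m(L,R)=\int_0^\infty K(L,x)\,q(x,R)\,dx.
\end{equation}

From now on, $\U$ carries the field of a quantum disc, independent of $\Gamma$, with the same marked points. Let $\LF_n$ be generated by the regions claimed in the first $n$ steps, viewed as quantum surfaces, and by the two lengths and the order of the beads of generations at most $n$. Propositions \ref{prop:cle} and \ref{prop:weld} have two consequences.
\begin{enumerate}
\item[(1)] \emph{Branching property.} Given $\LF_n$, the beads of $\LB_n$ are independent quantum discs with the prescribed lengths, each decorated by an independent copy of the construction.
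\item[(2)] \emph{Mean offspring.} For a child, let $L'$ be the length of its arc on $\eta_U$ and $R'$ that of its other arc. By the Mecke formula, the mean density of $(L',R')$ among the children of a bead with lengths $(L,R)$ is
\begin{equation}\label{eq:mean}
\frac{m(L',R')}{m(L,R)}\int_0^\infty K(L,x)\,(q*q)(x-L',R-R')\,dx.
\end{equation}
The active and passive lengths of this child are $(R',L')$, in this order.
\end{enumerate}

\subsection{The operator $T_\delta$}\label{ss:op}
For $|\mathrm{Re}\,x|<1$, a residue computation gives $F(x)=\int e^{xk}P(k)\,dk$, where
\[P(k)=\frac{\sin(\pi/\nu)}{2\pi(\cosh k+\cos(\pi/\nu))}>0.\]
As $F$ is even, Equation \eqref{eq:Jhat} holds with
\begin{equation}\label{eq:J}
J(k)=\frac{\nu\sin(2\pi\tau)}{\sin(\pi/\nu)}\int_\R e^{\tau(2v-k)}P(v)P(k-v)\,dv\ \asymp\ e^{-(1-\tau)|k|}.
\end{equation}
We also have $S(k)\asymp e^{-\tau|k|}$ and $S\le1/\nu$.

\begin{lemma}\label{lem:op}
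For $\delta\in(0,2)$, the operator $T_\delta$ is Hilbert--Schmidt. For nonzero nonnegative $f,g\in L^2$, the ratio $\langle f,T_\delta^ng\rangle/\Lambda(\delta)^n$ has a positive limit. The function $\Lambda$ is convex, and there is $\delta_*\in(1,2)$ such that $\Lambda<1$ on $[1,\delta_*)$ and $\Lambda>1$ on $(\delta_*,2)$.
\end{lemma}
\begin{proof}
The kernel is symmetric, strictly positive, and at most $Ce^{-c(|k|+|k'|)}$ with $c=\min(\tau,1-\delta/2)$. The first two assertions follow from this and the Perron--Frobenius (Jentzsch) theorem. Moreover, $\Lambda(\delta)$ is the supremum of $\langle f,T_\delta f\rangle$ over nonnegative unit vectors, and each of these is convex in $\delta$.

On the quadrant $\{k,k'<0\}$ the kernel is at least $ce^{-(1-\delta/2)(|k|+|k'|)}$, with $c$ independent of $\delta$. Hence $\Lambda(\delta)\to\infty$ as $\delta\uparrow2$. On the other hand, Young's inequality gives
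\[\Lambda(1)\le\nu^{-2}\widehat J(1/2)=\frac{(\tan t)/t}{(\tan t')/t'},\qquad t=\pi\tau,\quad t'=\frac{2\pi\tau}\nu.\]
Since $t<t'<\pi/2$, this is less than $1$. Convexity completes the proof.
\end{proof}

\subsection{Mean growth of the lengths}\label{ss:growth}
We first show that $K$ maps exponentials to positive mixtures of exponentials.

\begin{lemma}\label{lem:K}
There is a function $K_1$ such that $K(L,x)=L^{1-2\nu}K_1(x/L)$. Moreover,
\begin{equation}\label{eq:K}
\int_0^\infty e^{-aL}K(L,x)\,dL=\int_0^\infty b^{4\tau-1}(a/b)^{\tau-1}J(\log(a/b))\,e^{-bx}\,db .
\end{equation}
\end{lemma}
\begin{proof}
\textit{First}, we compute a Mellin transform of $q$. For $0<w<\nu-1$,
\[N(w):=\int_0^\infty\frac{a^{w-1}\,da}{\Phi(a,1)}=\frac\pi\nu\Big(\cot\frac{\pi w}\nu-\cot\frac{\pi(w+1)}\nu\Big)=\frac{\pi\sin(\pi/\nu)}{\nu\sin(\pi w/\nu)\sin(\pi(w+1)/\nu)}.\]
Write $1/\Phi$ as the Laplace transform of $q$. Tonelli's theorem and homogeneity then give
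\[\int_0^\infty q(x,R)R^{w+1-\nu}dR=\frac{N(w)}{\Gamma(w)\Gamma(\nu-1-w)}\,x^{w-1}.\]

\textit{Second}, we solve Equation \eqref{eq:weld} for $K$. Multiply it by $R^{w+1-\nu}$ and integrate in $R$. The left side is a Beta integral, and we find
\begin{equation}\label{eq:mellin}
\int_0^\infty K(L,x)x^{w-1}dx=\mathsf k(w)L^{w+1-2\nu},\qquad
\mathsf k(w)=\frac{\Gamma(w+2-\nu)\Gamma(2\nu-1-w)\Gamma(w)\Gamma(\nu-1-w)}{\Gamma(-\nu)\Gamma(\nu+1)N(w)}.
\end{equation}
Uniqueness of Mellin transforms gives the scaling form of $K$. In the interval $(0,\nu+1)$, the Gamma factors have simple poles at $\nu-1$, $\nu$ and $2\nu-1$, and these are zeros of $1/N$. So $\mathsf k$ is analytic on this interval. Since $K\ge0$, Landau's theorem extends Equation \eqref{eq:mellin} to all $w\in(0,\nu+1)$. Three applications of $\Gamma(z)\Gamma(1-z)=\pi/\sin(\pi z)$ give
\begin{equation}\label{eq:reflect}
\mathsf k(w)\,\frac{\Gamma(w-4\tau)}{\Gamma(w)}=\frac{\nu\sin(2\pi\tau)}{\sin(\pi/\nu)}\cdot\frac{\sin(\pi w/\nu)\,\sin(\pi(w+1)/\nu)}{\sin(\pi(2\nu-1-w))\,\sin(\pi(\nu-1-w))}=\widehat J(w-\nu-\tau).
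\end{equation}

\textit{Finally}, integrate both sides of Equation \eqref{eq:K} against $a^{z-1}da$, for $0<z<2-2\tau$. Note that $z+4\tau<\nu+1$. By the scaling form of $K$, the left side gives $\Gamma(z)\,\mathsf k(z+4\tau)\,x^{-z-4\tau}$. By Equation \eqref{eq:Jhat}, the right side gives $\widehat J(z+\tau-1)\,\Gamma(z+4\tau)\,x^{-z-4\tau}$. These agree by Equation \eqref{eq:reflect} with $w=z+4\tau$.
\end{proof}

\begin{proposition}\label{prop:growth}
Fix $\delta\in(1,2)$ and set $\omega=\nu+1-\delta$. Let $A\subset(0,1)$ be an interval of positive length. Starting from a unit disc, for all large $n$,
\[c\,\Lambda(\delta)^n\le\E\Big[\sum_{U\in\LB_n}\ell(U)^\omega1_{\{u(U)\in A\}}\Big]\le C\,\Lambda(\delta)^n,\]
where $c,C>0$ do not depend on $n$.
\end{proposition}
\begin{proof}
Let $y_n(L,R)$ be the same expectation for an initial disc with lengths $(L,R)$, and put
\[Y_n(a,b)=\iint e^{-aL-bR}\,m(L,R)\,y_n(L,R)\,dL\,dR.\]
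The function $y_n$ is homogeneous of degree $\omega$, so $Y_n$ is homogeneous of degree $\delta-2$. The quantity to be estimated is $\int_0^1y_n(u,1-u)\,du=\Gamma(-\nu)Y_n(1,1)/\Gamma(2-\delta)$.

\textit{First}, we derive a recursion. Decompose according to the first generation, using Equations \eqref{eq:mean} and \eqref{eq:K}. The Laplace transform of $q*q$ is $\Phi^{-2}$, and all the integrands are nonnegative. Therefore
\[Y_{n+1}(a,1)=\int_0^\infty b^{4\tau-1}(a/b)^{\tau-1}J(\log(a/b))\,\frac{Y_n(1,b)}{\Phi(b,1)^2}\,db.\]
The arguments of $Y_n$ are exchanged because the two arcs exchange their roles. Put $a=e^k$ and $b=e^{-k'}$. We have
\[\Phi(e^{-k'},1)=e^{-\tau k'}/S(k'),\qquad Y_n(1,e^{-k'})=e^{(2-\delta)k'}Y_n(e^{k'},1),\]
so that
\[Y_{n+1}(e^k,1)=\int_\R e^{(\tau-1)(k+k')}J(k+k')\,S(k')^2e^{(2-\delta-2\tau)k'}Y_n(e^{k'},1)\,dk'.\]
In terms of $\chi_n(k):=S(k)\,e^{(1-\tau-\delta/2)k}\,Y_n(e^k,1)$, this reads
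\[\chi_{n+1}=T_\delta\chi_n.\]

\textit{Next}, we check the initial condition. Since $\delta\in(1,2)$,
\[0<Y_0(a,1)\le C\int_0^1(ua+1-u)^{\delta-2}du\le C\min(1,a^{\delta-2}).\]
Thus $\chi_0$ is positive and decays exponentially in both directions, so it belongs to $L^2$.

\textit{Finally}, $Y_n(a,1)$ is decreasing in $a$, whence
\[c\,\langle1_{[0,1]},\chi_n\rangle\le Y_n(1,1)\le C\,\langle1_{[-1,0]},\chi_n\rangle.\]
We conclude by Lemma \ref{lem:op}.
\end{proof}

\section{The dimension of the interface}\label{sec:dim}
\subsection{The LQG metric}\label{ss:metric}
Let $D$ be the $\gamma$-LQG metric of the field, let $d_\gamma>2$ be its dimension, and put $\xi=\gamma/d_\gamma$. We use three facts.
\begin{enumerate}
\item[(1)] $D$ is a length metric which induces the Euclidean topology. Its internal metrics are determined locally by the field and are invariant under LQG coordinate changes. Adding a continuous function $f$ to the field multiplies the length element by $e^{\xi f}$ \cite{GM21}. In particular, each bead has an intrinsic metric, and its distances scale like $\ell^{2/d_\gamma}$.
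\item[(2)] For a whole-plane GFF, the diameter of a square, measured inside a larger square, has finite moments of every order less than $4d_\gamma/\gamma^2$ \cite{DFGPS}.
\item[(3)] (KPZ formula \cite[Theorem 1.4]{GP22}.) Let $X$ be a Borel set independent of a whole-plane GFF. Almost surely, its Euclidean dimension is $\alpha Q-\alpha^2/2$, where $\alpha/\xi$ is its dimension for $D$.
\end{enumerate}
On compact subsets, the field \eqref{eq:disc} is a whole-plane GFF plus a continuous function. So the KPZ formula applies to $\LI$.

For $\delta\in(1,2)$, we use the notation
\[\omega=\nu+1-\delta,\qquad p=\frac{\omega d_\gamma}2,\qquad\alpha=\xi p=\frac{\gamma\omega}2.\]
Then $\nu-1<\omega<\nu$, that is, $2/\gamma-\gamma/2<\alpha<2/\gamma$. Since $Q-\alpha=\gamma\delta/2$, we have
\begin{equation}\label{eq:kpz}
\alpha Q-\frac{\alpha^2}2=\frac{(\nu+1)^2-\delta^2}{2\nu},\qquad\qquad\alpha Q-\alpha^2>2-\frac\kappa2.
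\end{equation}
The inequality holds because the roots of $\alpha^2-Q\alpha+2-\kappa/2$ are $2/\gamma-\gamma/2$ and $\gamma$, and $2/\gamma<\gamma$. To prove Theorem \ref{thm:main}, it suffices to show that the dimension of $\LI$ for $D$ is the value of $p$ at $\delta=\delta_*$.

\begin{lemma}\label{lem:diam}
Fix $\delta\in(1,2)$.
\begin{enumerate}
\item[(1)] The internal diameter of a unit disc has a finite moment of order $p$.
\item[(2)] Let $X$ be a subset of the boundary of the strip, independent of the field \eqref{eq:disc}, with Hausdorff dimension less than $\alpha Q-\alpha^2$. Almost surely, $X$ can be covered by closures of subsets $V_i$ of the strip with $\sum_i\diam_D(V_i)^p$ arbitrarily small.
\end{enumerate}
\end{lemma}
\begin{proof}
\textit{First}, we bound the diameter for the field $h$ of Equation \eqref{eq:disc}. Choose $\alpha'$ with $\max(\alpha,\gamma/2)<\alpha'<2/\gamma$, and put $p'=\alpha'/\xi$. Then $\alpha'Q-\alpha'^2>1$ and $1<p'<4d_\gamma/\gamma^2$.

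Tile the strip by Whitney squares, and let $\mathcal W_j$ be the set of those with side $2^{-j}\pi$, for $j\ge j_0$. For such a square $B$, let $\Delta(B)$ be its diameter measured inside a slightly larger concentric square. On the larger square, $h^\dagger$ is the sum of three terms: a whole-plane GFF normalized at the scale of $B$, a centered Gaussian constant of variance $2j\log2+O(1)$, and a continuous function whose supremum has uniformly Gaussian tails. Also, $\E[\sup_{|s-t|\le\pi}e^{\alpha'Y_s}]\le Ce^{-c|t|}$, because $Y$ is negative and is stochastically dominated by a Brownian motion with negative drift. By fact (2) and H\"older's inequality, for every $\eps>0$,
\[\E[\Delta(B)^{p'}]\le C\,2^{-j(\alpha'Q-\alpha'^2-\eps)}e^{-c|t|},\]
where $t$ is the real part of the center of $B$. Every point is joined to the central line through a bounded number of squares of each size. Hence
\[\diam_D\le C\sum_{B\in\mathcal W_{j_0}}\Delta(B)+C\sum_{j}\max_{B\in\mathcal W_j}\Delta(B).\]
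There are $O(2^j)$ squares of $\mathcal W_j$ per unit length, so the right side is in $L^{p'}$.

\textit{Second}, we condition on the length. Let $\ell(h)$ be the boundary length of $h$. Integrating over $\mathbf c$ shows that a unit disc is obtained by weighting the law of $h$ by $\ell(h)^{\nu-1}$ and then shifting the field to unit length. The moment in (1) is therefore a constant times $\E[\diam_D^p\,\ell(h)^{\nu-1-\omega}]$. The exponent $\nu-1-\omega$ is negative. All negative moments of $\ell(h)$ are finite, since this holds for Gaussian multiplicative chaos on an interval \cite{RV14} and $\sup_{[0,1]}|Y|$ has all exponential moments. H\"older's inequality gives (1).

\textit{Finally}, we prove (2). We may assume that $X$ is bounded. Near $X$, the field is a free-boundary GFF in the half-plane plus a function which is continuous up to the boundary. It suffices to treat this GFF. Let $h_r(x)$ be its semicircle averages. For an interval $I$ of length $r<1/10$ centered at $x$, let $V_I=I\times(0,r]$, and measure its diameter inside the half-disc of radius $3r$ at $x$. The field in this half-disc, minus $h_{3r}(x)$, is independent of $h_{3r}(x)-h_1(x)$. The latter is a Gaussian of variance $2\log(1/3r)$. By scaling,
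\[\E\big[(e^{-\xi h_1(x)}\diam_DV_I)^p\big]=C\,r^{\alpha Q-\alpha^2},\]
where $C<\infty$ by the Whitney square argument of the first step. The function $h_1$ is locally bounded. Now cover $X$, independently of the field, by intervals for which $\sum|I|^{\alpha Q-\alpha^2}$ is arbitrarily small.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}---upper bound}\label{ss:upper}
Start from a unit disc and fix $\delta\in(1,\delta_*)$. Let $\Theta$ be the union, over all beads $U$, of the intersection of $\eta_U$ with the passive arc of $U$. A point of $\overline U$ that is not claimed in $U$ lies in $\Theta$ or in the closure of a child of $U$. By induction,
\[\LI\subset\Theta\cup\bigcup_{U\in\LB_n}\overline U\qquad\text{for every }n.\]
Since $D$ is continuous, the $D$-diameter of $\overline U\cap\U$ is at most the internal diameter of $U$. We treat the two parts of the cover separately.
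\begin{enumerate}
\item[(a)] By the branching property, Lemma \ref{lem:diam}(1) and Proposition \ref{prop:growth},
\[\E\Big[\sum_{U\in\LB_n}\diam_D(\overline U\cap\U)^p\Big]\le C\,\E\Big[\sum_{U\in\LB_n}\ell(U)^\omega\Big]\le C\Lambda(\delta)^n\longrightarrow0.\]
Thus $\LI\setminus\Theta$ has zero $p$-dimensional Hausdorff measure for $D$.
\item[(b)] Embed a bead $U$ in the strip. The curve $\eta_U$ is independent of the field, and it meets the passive arc in a set of dimension $2-\kappa/2$. By Equation \eqref{eq:kpz}, Lemma \ref{lem:diam}(2) applies to this set. There are countably many beads, so $\Theta\cap\U$ also has zero $p$-dimensional Hausdorff measure for $D$.
\end{enumerate}
Hence $\LI$ has dimension at most $p$ for $D$. Let $\delta\uparrow\delta_*$ and apply the KPZ formula. We obtain that the Euclidean dimension of $\LI$ is almost surely at most $d(\kappa')$. \qed

\subsection{Proof of Theorem \ref{thm:main}---lower bound}\label{ss:lower}
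In this section we fix $\delta\in(\delta_*,2)$, so that $\Lambda(\delta)>1$. We will extract a subtree of beads along whose branches the surfaces form a stationary sequence.

A \textbf{rule} selects beads of some fixed generation $n$ in a unit disc, using only $\LF_n$ and independent coins. We require that, for some constant $N$, it selects at most $N$ beads, all with lengths in $[1/N,N]$. Its \textbf{yield} from the initial type $u$ is the measure
\[M_u(A)=\E_u\Big[\sum_{U\text{ selected}}\ell(U)^\omega1_{\{u(U)\in A\}}\Big].\]
Two rules are composed by applying the second one inside each bead selected by the first, after rescaling. By the branching property, the yields then compose as kernels. Let $A_0=[1/3,2/3]$, and let $\varrho$ be the uniform probability measure on $A_0$.

\begin{lemma}\label{lem:rule}
There is a rule with $M_u=\varrho$ for almost every $u\in A_0$, such that every selected bead has length at most $1/2$ and has its closure inside the open initial domain.
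\end{lemma}
\begin{proof}
We build the rule from three pieces. Below, $A,A',A_1,A_2,A_3$ are compact intervals in $(0,1)$.

\smallskip
(a) \emph{Given $A$ and a small enough $\eps$, there is $c>0$ with the following property. For every $A'$, some rule selects only beads of length at most $\eps$, and satisfies $M_u\ge c\,\mathrm{Leb}|_{A'}$ for almost every $u\in A$.}

The function $q*q$ is bounded below on compact subsets of the open quadrant. To see this, restrict to chains with exactly one large bead, the remaining beads having small total length, and use the positivity of $m$. By Lemma \ref{lem:K}, there is a compact interval of $(0,\infty)$ on which $K(u,\cdot)$ has mass bounded below, uniformly in $u\in A$. So the density \eqref{eq:mean} is bounded below on $\{L'+R'\le\eps\}$. Select the children with length in $[\eps/2,\eps]$ and type in $A'$. Their number is bounded, since each of them uses a definite portion of the passive arc.

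\smallskip
(b) \emph{There are $A_1,A_2$ and a rule which selects only beads with closure inside the open domain, and for which $\int_{A_1}M_u(A_2)\,du>0$.}

Take $U\in\LB_1$. Its passive arc contains an interval which lies inside the open domain. By scale invariance, $\eta_U$ hits this interval with positive probability. Because of the Poisson structure of the chain and the continuity of $\eta_U$, arbitrarily small children of $U$ accumulate at the hitting point. So, with positive probability, some bead of $\LB_2$ has its closure inside the open domain. Whether a bead of $\LB_2$ has this property is determined by $\LF_2$. Indeed, it depends only on the positions of its two arcs, measured by quantum length, relative to the endpoints of its parent and to the pinch points of the claimed regions. Select one such bead, and truncate its length and the initial and final types.

\smallskip
(c) \emph{There is $c>0$ such that, for every large $n$, there are $A_3$ and a rule which selects only beads of length at most $1$, with $\int_{A_3}M_u(A_0)\,du\ge c\Lambda(\delta)^n$.}

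Take $\delta'\in(1,\delta_*)$ and $\omega'=\nu+1-\delta'>\omega$. Then $\ell^\omega1_{\{\ell>1\}}\le\ell^{\omega'}$. Apply the lower bound of Proposition \ref{prop:growth} with $\delta$, and its upper bound with $\delta'$. The beads of $\LB_n$ with $\ell\le1$ and type in $A_0$ thus contribute at least $c\Lambda(\delta)^n-C$. By monotone convergence, we can truncate the initial type, the lengths and the number of beads, and keep half of this contribution.

\smallskip
Now compose five rules: (a) from $A_0$ to $A_1$; then (b); then (a) from $A_2$ to $A_3$; then (c); then (a) from $A_0$ to $A_0$. Choose the values of $\eps$ so small that the final lengths are at most $1/2$. The constant in (a) does not depend on the target interval. So the composed yield is at least $c\Lambda(\delta)^n\varrho$, with $c$ independent of $n$. For large $n$ we get $M_u\ge\varrho$. Finally, keep each selected bead, of type $u'$ say, independently with probability $(d\varrho/dM_u)(u')$.
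\end{proof}

\begin{proof}[Proof of the lower bound]
Start from a unit disc whose type has law $\varrho$. Apply the rule of Lemma \ref{lem:rule}, then apply it again inside every selected bead, and so on. This produces a tree of beads. Let $\partial$ be the set of its infinite rays $(U_0,U_1,\dots)$. Along a ray, $\ell_j:=\ell(U_j)$ satisfies $1/N\le\ell_{j+1}/\ell_j\le1/2$, and $\overline{U_{j+1}}\subset U_j$. For each ray, choose a point in $\bigcap_j\overline{U_j}$. This point lies in an open bead of every generation, so it belongs to $\LI$.

\smallskip
\textit{First}, we construct a measure on $\partial$. Let $Z_j$ be the sum of $\ell(U)^\omega$ over level $j$ of the tree. Since $M_u$ has mass one, $Z$ is a martingale with mean one. The branching property gives
\[\E[(Z_{j+1}-Z_j)^2]\le N^2\,\E\Big[\sum_{U\text{ of level }j}\ell(U)^{2\omega}\Big]\le N^22^{-j\omega},\]
so $Z$ converges in $L^2$. The same holds in the subtree of each bead $U$; call the limit $\mm(U)$. These limits define a finite measure $\mm$ on $\partial$, whose total mass has mean one. Let $\QQ$ be the probability measure obtained by sampling the whole configuration, and then a ray according to $\mm$.

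\smallskip
\textit{Second}, we show stationarity. Let $\Omega_j$ be the quantum surface $U_j$, rescaled to unit length, together with the curves and coins inside it and the remainder of the ray. For a bounded function $\Psi$, put $\psi(u)=\E_u[\int\Psi(\Omega_0)\,d\mm]$. By the branching property,
\[\E_\QQ[\Psi(\Omega_1)]=\iint\psi(u')\,M_u(du')\,\varrho(du)=\int\psi\,d\varrho=\E_\QQ[\Psi(\Omega_0)].\]
Also, $\Omega_{j+1}$ is obtained from $\Omega_j$ by a map which does not depend on $j$. So $(\Omega_j)$ is stationary under $\QQ$.

Let $r_j>0$ be the infimum of the $D$-lengths of paths in $U_j$ that start in $\overline{U_{j+1}}$ and leave every compact subset of $U_j$. Then
\[G_j=\frac{\mm(U_j)}{\ell_j^\omega}+\frac{\ell_j^{2/d_\gamma}}{r_j}\]
is a fixed finite function of $\Omega_j$. By Birkhoff's theorem, $\QQ$-almost surely there is $G<\infty$ such that the indices $j$ with $G_j\le G$ have positive density. Call these indices \emph{good}. The ratio of two consecutive good indices tends to one.

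\smallskip
\textit{Third}, we check the mass distribution condition. Fix such a ray and a small $r>0$. Let $j$ be the last good index with $\ell_j^{2/d_\gamma}>Gr$, and let $j'$ be the next good index. Then $\ell_{j'}^{2/d_\gamma}\le Gr$. Since $j'-j=o(j)$ and $j=O(\log(1/r))$, it follows that $\ell_j^{2/d_\gamma}\le r^{1-o(1)}$.

Let $V$ be a set of $D$-diameter at most $r$ which contains the point of this ray. Since $r<r_j$, we have $V\subset U_j$. Distinct beads of the same level are disjoint, so every ray whose point is in $V$ passes through $U_j$. The total mass of these rays is at most
\[\mm(U_j)\le G\ell_j^\omega\le r^{p-o(1)}.\]
By the mass distribution principle, $\LI$ has dimension at least $p$ for $D$ on the event $\{\mm\ne0\}$. This event has positive probability.

\smallskip
\textit{Finally}, the KPZ formula and Equation \eqref{eq:kpz} show that, with positive probability, the Euclidean dimension of $\LI$ is at least $((\nu+1)^2-\delta^2)/(2\nu)$. By Proposition \ref{prop:cle}, the set $\LI$ contains a conformal or anticonformal image of an independent copy of itself in each of the infinitely many beads of $\LB_1$. So the bound holds almost surely. Letting $\delta\downarrow\delta_*$ completes the proof of Theorem \ref{thm:main}.
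\end{proof}

\subsection{Proof of Theorem \ref{thm:limit}}\label{ss:limit}
\begin{lemma}\label{lem:limit}
For each $\delta\in(0,2)$, the infimum $e(\delta)$ is attained, and $(1-\Lambda(\delta))/(\nu-1)\to e(\delta)$ as $\nu\downarrow1$.
\end{lemma}
\begin{proof}
Put $\eps=\nu-1$ and $x=\delta/2+iv$. Take $\eps$ so small that $\delta/2<1-\tau$. Define
\[A_\eps(k)=\frac{1-S(k)^2}\eps,\qquad B_\eps(v)=\frac{1-\mathrm{Re}\,\widehat J(x)}\eps,\qquad B'_\eps(v)=\frac{1-|\widehat J(x)|}\eps.\]
We have
\[\log S(k)=-\int_1^\nu\frac k2\coth\frac{sk}2\,ds,\qquad\log F(\zeta)=-\int_{1/\nu}^1\pi\zeta\cot(\pi s\zeta)\,ds.\]
The second integrand equals $\pi|\mathrm{Im}\,\zeta|+O(1)$ when $|\mathrm{Im}\,\zeta|\ge1$ and $\mathrm{Re}\,\zeta$ is bounded. Consequently, $A_\eps\to k\coth(k/2)$ and $B_\eps,B'_\eps\to V_\delta$ locally uniformly, and
\begin{equation}\label{eq:coercive}
A_\eps\ge c\min(|k|,1/\eps),\qquad c\min(|v|,1/\eps)-C\le B'_\eps\le B_\eps\le C(1+|v|).
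\end{equation}
For real $f$ and $g=Sf$, Fourier inversion in Equation \eqref{eq:Jhat} gives
\begin{equation}\label{eq:fourier}
\langle f,T_\delta f\rangle=\int\widehat J(x)\,\widehat g(v)^2\,dv.
\end{equation}

\textit{First}, let $g\in C_c^\infty$ be a real unit vector which is even or odd, and let $f=g/S$. Then $\widehat g^{\,2}=\pm|\widehat g|^2$, and Equation \eqref{eq:fourier} gives
\[\Lambda(\delta)\ge\frac{1-\eps\int B_\eps|\widehat g|^2}{\int g^2/S^2}=1-\eps\,\mathcal E_\delta(g)+o(\eps).\]
The form $\mathcal E_\delta$ splits over real and imaginary parts and over even and odd parts, and $C_c^\infty$ is a core for it. Therefore $\limsup(1-\Lambda(\delta))/\eps\le e(\delta)$.

\textit{Next}, let $f_\eps$ be the positive unit eigenfunction of $T_\delta$, and let $g_\eps=Sf_\eps$. By Equation \eqref{eq:fourier},
\[\frac{1-\Lambda(\delta)}\eps\ge\int A_\eps f_\eps^2+\int B'_\eps|\widehat{g_\eps}|^2.\]
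The left side is bounded above. By Equation \eqref{eq:coercive}, we have $\|g_\eps\|\to1$, and both $|g_\eps|^2$ and $|\widehat{g_\eps}|^2$ are tight as $\eps\to0$. By the Kolmogorov--Riesz criterion, every sequence $\eps\to0$ has a subsequence along which $g_\eps$ converges in $L^2$ to a unit vector $g$. As $f_\eps\ge g_\eps$, Fatou's lemma gives $\liminf(1-\Lambda(\delta))/\eps\ge\mathcal E_\delta(g)\ge e(\delta)$ along this subsequence. Together with the first step, this proves both assertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
By Lemmas \ref{lem:op} and \ref{lem:limit}, the function $e$ is concave. We have $V_1(v)=2\pi v\tanh(\pi v)-2\ge-2$, and $k\coth(k/2)>2$ for $k\ne0$. Since the infimum is attained, $e(1)>0$.

As $\delta\uparrow2$, the function $V_\delta$ is the sum of $-(2-\delta)/((1-\delta/2)^2+v^2)$ and a term bounded by $C(1+|v|)$. The first term converges to $-2\pi$ times the Dirac mass at zero. For $f(k)=(1+|k|)^{-1-s}$ with small $s>0$, we get
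\[\limsup_{\delta\uparrow2}\mathcal E_\delta(f)\le\frac Cs-\Big(\int f\Big)^2=\frac Cs-\frac4{s^2}<0.\]
So there is $\delta_4\in(1,2)$ such that $e>0$ on $[1,\delta_4)$ and $e<0$ on $(\delta_4,2)$, and $e(\delta_4)=0$. By Lemma \ref{lem:limit}, $\delta_*(\kappa')\to\delta_4$ as $\kappa'\downarrow4$. This gives the first limit.

For the second limit, fix $\delta<2$ and let $\nu\uparrow2$. The factor $\sin(2\pi\tau)$ in Equation \eqref{eq:J} tends to zero, while the other factors in the kernel are bounded by $Ce^{-c(|k|+|k'|)}$ uniformly. Thus $\Lambda(\delta)\to0$. It follows that $\delta_*(\kappa')\to2$ and $d(\kappa')\to(9-4)/4=5/4$.
\end{proof}

\begin{thebibliography}{DFGPS}
\bibitem[AHS23]{AHS23} M. Ang, N. Holden and X. Sun. Conformal welding of quantum disks. \emph{Electron. J. Probab.} 28, 2023.
\bibitem[AHS24]{AHS24} M. Ang, N. Holden and X. Sun. Integrability of SLE via conformal welding of random surfaces. \emph{Comm. Pure Appl. Math.} 77, 2024.
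\bibitem[BBCK18]{BBCK18} J. Bertoin, T. Budd, N. Curien and I. Kortchemski. Martingales in self-similar growth-fragmentations and their connections with random planar maps. \emph{Probab. Theory Related Fields} 172, 2018.
\bibitem[CN06]{CN06} F. Camia and C. Newman. Two-dimensional critical percolation: the full scaling limit. \emph{Comm. Math. Phys.} 268, 2006.
\bibitem[DFGPS]{DFGPS} J. Dub\'edat, H. Falconet, E. Gwynne, J. Pfeffer and X. Sun. Weak LQG metrics and Liouville first passage percolation. \emph{Probab. Theory Related Fields} 178, 2020.
\bibitem[DMS21]{DMS21} B. Duplantier, J. Miller and S. Sheffield. Liouville quantum gravity as a mating of trees. \emph{Ast\'erisque} 427, 2021.
\bibitem[GM21]{GM21} E. Gwynne and J. Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.} 223, 2021; and Conformal covariance of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57, 2021.
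\bibitem[GP22]{GP22} E. Gwynne and J. Pfeffer. KPZ formulas for the Liouville quantum gravity metric. \emph{Trans. Amer. Math. Soc.} 375, 2022.
\bibitem[KKMT26]{KKMT} E. Kammerer, K. Kavvadias, J. Miller and Y. Tian. The conformally invariant metric on $\CLE_4$ I, II, III. arXiv:2609.04138, 2609.04139, 2609.04140, 2026.
\bibitem[KP76]{KP76} J.-P. Kahane and J. Peyri\`ere. Sur certaines martingales de Benoit Mandelbrot. \emph{Adv. Math.} 22, 1976.
\bibitem[MS16]{MS16} J. Miller and S. Sheffield. Imaginary geometry I, II, III. \emph{Probab. Theory Related Fields} 164; \emph{Ann. Probab.} 44; \emph{Ann. of Math.} 184, 2016.
\bibitem[MSW21]{MSW21} J. Miller, S. Sheffield and W. Werner. Non-simple conformal loop ensembles on Liouville quantum gravity and the law of CLE percolation interfaces. \emph{Probab. Theory Related Fields} 181, 2021.
\bibitem[MW86]{MW86} R. D. Mauldin and S. C. Williams. Random recursive constructions: asymptotic geometric and topological properties. \emph{Trans. Amer. Math. Soc.} 295, 1986.
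\bibitem[MW17]{MW17} J. Miller and H. Wu. Intersections of SLE paths: the double and cut point dimension of SLE. \emph{Probab. Theory Related Fields} 167, 2017.
\bibitem[NQSZ23]{NQSZ} P. Nolin, W. Qian, X. Sun and Z. Zhuang. Backbone exponent for two-dimensional percolation. arXiv:2309.05050, 2023.
\bibitem[RV14]{RV14} R. Rhodes and V. Vargas. Gaussian multiplicative chaos and applications: a review. \emph{Probab. Surv.} 11, 2014.
\bibitem[She09]{She09} S. Sheffield. Exploration trees and conformal loop ensembles. \emph{Duke Math. J.} 147, 2009.
\bibitem[WaW17]{WaW17} M. Wang and H. Wu. Level lines of Gaussian Free Field I: zero-boundary GFF. \emph{Stochastic Process. Appl.} 127, 2017. arXiv:1412.3839.
\bibitem[WeW13]{WeW13} W. Werner and H. Wu. On conformally invariant CLE explorations. \emph{Comm. Math. Phys.} 320, 2013.
\end{thebibliography}
\end{document}
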